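\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{booktabs,multirow}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\avg}{\mathrm{avg}}
\newcommand{\amc}{\textup{\textsf{Average Monochromatic-Clique}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Almost Polynomial Inapproximability of\\ Permutation Flow Shop Scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Permutation Flow Shop Scheduling, $n$ jobs pass through a line of $m$ machines, and all the machines must process the jobs in the same order. The problem has been studied since 1954. The best known approximation ratio is $O(\sqrt{\min\{n,m\}})$ (Nagarajan, Sviridenko, Math.\ Oper.\ Res.\ 2009), and it has been open whether a constant ratio is possible. We answer this question in the negative. The following hold for every constant $\epsilon>0$.
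\begin{enumerate}
\item The minimum makespan is NP-hard to approximate within $2^{(\log nm)^{1-\epsilon}}$, even when every processing time is $0$ or $1$.
\item The minimum total completion time is NP-hard to approximate within the same factor.
\item It is NP-hard to tell a $k$-colorable graph on a vertex set $V$ from one in which every assignment of $k$ colors leaves a monochromatic clique of size $2^{(\log |V|)^{1-\epsilon}}$. A stronger form of this statement is the source of the first two results.
\end{enumerate}
To our knowledge, even a polynomial time approximation scheme for the makespan had not been ruled out before.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The flow shop is one of the oldest models in scheduling theory. There are $m$ machines and $n$ jobs, and every job visits the machines in the order $1,2,\ldots,m$. Job $j$ needs $p_{i,j}$ units of time on machine $i$, and a machine handles one job at a time. In the \emph{permutation} flow shop, jobs cannot overtake each other, as on a conveyor belt. A schedule is then a single ordering of the jobs. The two standard objectives are the makespan, which is the time at which the last job finishes, and the sum of the completion times.

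For the makespan, the case of few machines is well understood. Johnson~\cite{Joh54} solved the problem for $m=2$. Garey, Johnson, and Sethi~\cite{GJS76} proved that it is strongly NP-hard for $m=3$, and Hall~\cite{Hal98} gave a Polynomial Time Approximation Scheme (PTAS) for every fixed $m$.

Much less is known when $m$ is part of the input. Sviridenko~\cite{Svi04} obtained an $O(\sqrt{m\log m})$ factor algorithm. Nagarajan and Sviridenko~\cite{NS09} improved the factor to $O(\sqrt{\min\{n,m\}})$, and obtained the same guarantee for the weighted sum of completion times. The makespan algorithms are analyzed against the trivial lower bound, namely the larger of the maximum machine load and the maximum job length. An example of Potts, Shmoys, and Williamson~\cite{PSW91} shows that no better ratio can be proved against this bound. The example says nothing about other algorithms, however. As far as we know, strong NP-hardness has remained the best hardness result for the makespan; see~\cite{GHS26} for a recent account of the problem. Thus, everything from a PTAS to a ratio of $\sqrt{\min\{n,m\}}$ has been possible.

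\subsection{Our Results}

We rule out constant and polylogarithmic approximation ratios for both objectives, assuming only $\mathsf{P}\neq\mathsf{NP}$.

\subsubsection{Permutation Flow Shop}

\begin{theorem}
\label{thm:makespan}
For every constant $\epsilon>0$, the minimum makespan of a permutation flow shop with $n$ jobs and $m$ machines is NP-hard to approximate within $2^{(\log nm)^{1-\epsilon}}$. This holds even when all processing times are in $\{0,1\}$.
\end{theorem}

\begin{theorem}
\label{thm:sum}
For every constant $\epsilon>0$, the minimum total completion time of a permutation flow shop is NP-hard to approximate within $2^{(\log nm)^{1-\epsilon}}$, again with processing times in $\{0,1\}$.
\end{theorem}

Our reduction resembles the approach that Sandeep~\cite{San21}, building on Chekuri and Khanna~\cite{CK04}, used to prove almost optimal hardness of Vector Scheduling. There, the jobs are the vertices of a graph, a schedule is read as a coloring, and each clique of a certain size gets its own coordinate. A proper coloring then has load $1$, while a monochromatic clique forces a large load. The main work in~\cite{San21} is to formulate a stronger version of this \emph{Monochromatic Clique} problem and use it to obtain hardness with large cliques.

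In our setting, schedules are orderings. Cutting an ordering of the jobs into intervals gives a coloring. When the processing times are $0$ or $1$, the makespan is the length of the longest monotone chain of ones in the matrix $(p_{i,j})$ after its columns are reordered. We would like such a chain to pick up a monochromatic clique in every interval. The difficulty is that a chain does not just select the worst coordinate. It also collects ones from the other machines that it passes, and these drown out the contribution of a single clique. One can make the extra terms negligible by splitting each job into many small copies. But the copies can then be spread evenly over time, and the coloring problem disappears.

We therefore work with a new strengthening, \emph{Average Monochromatic Clique}. Its vertices are local views of a proof, and two views are adjacent if they disagree at some position of the proof. In the NO case, every well-spread color class has a large clique not just somewhere, but on average over the positions. We split the jobs into copies and use two kinds of machines.
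\begin{enumerate}
\item The \emph{balancing} machines behave like the coordinates of Vector Scheduling. They force most intervals of a good schedule to be well spread.
\item The \emph{counting} machines come in blocks, one for each position and value. A block lists the copies in the reverse of their intended order. In the intended schedule, a color class pays for the block only once, however many of its copies use it. In an arbitrary schedule, a single copy is enough to incur the full charge. Hence, spreading the copies out no longer helps.
\end{enumerate}
The link between permutation schedules and increasing subsequences, on which the second item relies, goes back to~\cite{PSW91,NS09}.

\subsubsection{Monochromatic Clique}

The Monochromatic Clique problem is implicit in~\cite{CK04} and was defined by Im, Kell, Kulkarni, and Panigrahi~\cite{IKKP19}. Sandeep~\cite{San21} proved it hard for cliques of size $(\log |V|)^C$, for every constant $C$, assuming that $\mathsf{NP}$ has no zero-error quasi-polynomial time algorithms. Our hardness result for the average version gives the following as a by-product.

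\begin{theorem}
\label{thm:mc}
For every constant $\epsilon>0$, given a graph $G=(V,E)$ and an integer $k$, it is NP-hard to distinguish the case that $G$ is $k$-colorable from the case that every assignment of $k$ colors to $V$ has a monochromatic clique of size at least $2^{(\log |V|)^{1-\epsilon}}$.
\end{theorem}

We prove the hardness of the average version from the PCP for quadratic equations of Dinur, Fischer, Kindler, Raz, and Safra~\cite{DFKRS11}. The graph of conflicting views is the usual one from~\cite{FGLSS96}. A correct proof gives only one independent set in this graph, whereas a schedule has to place every job. Following Feige and Kilian~\cite{FK98}, we get a coloring by making the proof zero-knowledge, so that each test sees a uniformly random accepting view.

We need to do this while keeping the error very small. We hide each variable as the value at the origin of a random affine function on a plane, as in secret sharing~\cite{Sha79}, and let each test read a line that misses the origin. That a polynomial vanishes at the origin is certified by writing it as $x_1H_1+x_2H_2$, a device familiar from~\cite{BS08}. The soundness analysis adapts Wolff's hairbrush argument for the Kakeya problem~\cite{Wol99}. Apart from the theorem of~\cite{DFKRS11}, our proofs are self-contained.

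\medskip
Table~\ref{table:results} places the scheduling results next to the known algorithms.

\begin{table}[ht]
\centering
\small
\begin{tabular}{@{}llll@{}}\toprule
Objective & Machines & Algorithm & Hardness\\ \midrule
\multirow{3}{*}{Makespan} & $m=2$ & Exact~\cite{Joh54} & \\
 & Fixed $m\geq 3$ & PTAS~\cite{Hal98} & Strongly NP-hard~\cite{GJS76}\\
 & Arbitrary $m$ & $O(\sqrt{\min\{n,m\}})$~\cite{NS09} & $2^{(\log nm)^{1-\epsilon}}$ (Theorem~\ref{thm:makespan})\\ \midrule
$\sum_j C_j$ & Arbitrary $m$ & $O(\sqrt{\min\{n,m\}})$~\cite{NS09} & $2^{(\log nm)^{1-\epsilon}}$ (Theorem~\ref{thm:sum})\\
\bottomrule
\end{tabular}
\caption{Approximability of Permutation Flow Shop Scheduling.}
\label{table:results}
\end{table}

\subsection{Related Work}

\noindent\textbf{Shops with overtaking.} If each machine may use its own order, the flow shop has polylogarithmic approximation algorithms; see~\cite{FS02,MS11} and the references there. For that problem, Williamson \textit{et al}.~\cite{WHH97} proved a hardness factor of $\frac54$ for the makespan, and Hoogeveen, Schuurman, and Woeginger~\cite{HSW01} ruled out a PTAS for the total completion time. Theorem~\ref{thm:makespan} shows that forbidding overtaking makes the makespan much harder to approximate.

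\smallskip\noindent\textbf{Reductions from coloring.} The closest hardness results in shop scheduling are due to Mastrolilli and Svensson~\cite{MS11}. By reductions from graph coloring, they ruled out constant factors for job shops and for flow shops in which jobs may skip machines, and obtained almost logarithmic factors under a stronger assumption. Their reductions use operations of widely different lengths, and their results do not cover permutation schedules.

\subsection{Organization}

Section~\ref{sec:prelims} contains the definitions and the PCP theorem that we use. Section~\ref{sec:amc} introduces Average Monochromatic Clique and proves its hardness. Section~\ref{sec:pfs} gives the reduction to the flow shop. Section~\ref{sec:conclusion} lists what remains open.

\section{Preliminaries}
\label{sec:prelims}

\noindent\textbf{Notations.} We write $[n]=\{1,\ldots,n\}$, and $\chi(G)$ for the chromatic number of $G$. Logarithms are to base $2$. Lines and planes over a finite field $\F$ are affine, and an affine function is a polynomial of degree at most $1$.

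\smallskip\noindent\textbf{Problem Statement.}

\begin{definition}[Permutation Flow Shop]
The input is a set $J$ of $n$ jobs and non-negative integers $p_{i,j}$ for $i\in[m]$, $j\in J$. A schedule is a bijection $\pi:[n]\to J$. The $t$-th job leaves machine $i$ at time
\[
C_\pi(i,t)=p_{i,\pi(t)}+\max\{C_\pi(i-1,t),\,C_\pi(i,t-1)\},
\]
where $C_\pi(0,t)=C_\pi(i,0)=0$. The makespan of $\pi$ is $C_\pi(m,n)$, and its total completion time is $\sum_{t\in[n]}C_\pi(m,t)$.
\end{definition}

\noindent\textbf{Chains.} Suppose that all processing times are in $\{0,1\}$, and fix a schedule $\pi$. A \emph{cell} is a pair $(i,t)$ with $p_{i,\pi(t)}=1$. A \emph{chain} is a sequence of distinct cells along which both coordinates are non-decreasing. The following is the standard critical path formula.

\begin{proposition}
\label{prop:chain}
$C_\pi(m,t)$ is the maximum length of a chain that uses only the first $t$ jobs of $\pi$.
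\end{proposition}
\begin{proof}
Unrolling the recurrence, $C_\pi(m,t)$ is the largest number of cells on a lattice path from $(1,1)$ to $(m,t)$ that increases one coordinate by $1$ in each step. The cells on such a path form a chain, and every chain in $[m]\times[t]$ lies on such a path.
\end{proof}

We will also use the obvious fact that a sequence in $[a]\times[b]$ along which both coordinates are non-decreasing takes at most $a+b-1$ distinct values.

\smallskip\noindent\textbf{Quadratic Equations.} A quadratic equation over $\F$ has the form $P=0$, where $P$ is a polynomial of degree at most $2$. We use the NP-hardness of Gap Quadratic Solvability, which is the main result of~\cite{DFKRS11}.

\begin{theorem}[\cite{DFKRS11}]
\label{thm:qs}
For every constant $\beta\in(0,1)$, there is a constant $d$ such that the following problem is NP-hard. Given $N$ quadratic equations over a finite field $\F$ of size $q=2^{\Theta((\log N)^\beta)}$, each depending on at most $d$ variables, distinguish between:
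\begin{enumerate}
\item (Completeness.) Some assignment satisfies all the equations.
\item (Soundness.) Every assignment satisfies at most a $2/q$ fraction of the equations.
\end{enumerate}
\end{theorem}

\section{Average Monochromatic Clique}
\label{sec:amc}

We first define the problem, state its hardness, and deduce Theorem~\ref{thm:mc}. We then prove a lemma on lines in $\F^3$ and use it to establish the hardness.

\subsection{Views and Conflicts}

\begin{definition}[View system]
A view system consists of a finite set $Z$ of positions, positive integer weights $\mu(z)$ for $z\in Z$ (given in unary), a finite alphabet $\Sigma$, and $M\geq2$ tests. Each test $r\in[M]$ has a scope $Z_r\subseteq Z$ and an explicitly listed set $\Lambda_r$ of exactly $L$ functions from $Z_r$ to $\Sigma$. A \emph{view} of the test $r$ is a pair $(r,f)$ with $f\in\Lambda_r$.

The \emph{conflict graph} has the $ML$ views as its vertices. Views $(r,f)$ and $(r',f')$ are adjacent if $f(z)\neq f'(z)$ for some $z\in Z_r\cap Z_{r'}$.
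\end{definition}

For a view system, we always write
\[
K=\sum_{z\in Z}\mu(z)\qquad\text{and}\qquad \lambda=\lceil\log (ML)\rceil .
\]
A set $X$ of views \emph{meets} a test if it contains a view of that test. We define
\[
\val_X(z)=\{f(z): (r,f)\in X,\ z\in Z_r\},\qquad
\avg(X)=\frac1K\sum_{z\in Z}\mu(z)\,|\val_X(z)| .
\]
The views of a single test form a clique. Also, picking one view for each value in $\val_X(z)$ gives a clique of size $|\val_X(z)|$ inside $X$, and $\avg(X)$ is the weighted average size of these cliques. In particular, an independent set $X$ has at most one view of each test and satisfies $|\val_X(z)|\leq1$ for all $z$.

\begin{definition}[\amc$(g)$]
Given a view system with conflict graph $G$ and a positive integer $g$, distinguish between:
\begin{enumerate}
\item (YES case) $\chi(G)\leq\lambda L$.
\item (NO case) Every set $X$ of views that meets more than $M/g$ tests has $\avg(X)>g$.
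\end{enumerate}
\end{definition}

\begin{theorem}
\label{thm:amc}
Fix $\beta\in(0,1)$. There is a deterministic polynomial time reduction from the problem in Theorem~\ref{thm:qs} to \amc$(g)$ that maps the completeness case to the YES case and the soundness case to the NO case. For a system of $N$ equations, it has $g=2^{\Omega((\log N)^\beta)}$.
\end{theorem}

The proof is in Section~\ref{subsec:amc-proof}. Since the output has size $N^{O(1)}$, we have $\lambda=O(\log N)$. Thus, if $\epsilon\in(0,1)$ and $\beta=1-\epsilon/2$, then for every constant $c$ and all large enough $N$,
\begin{equation}
\label{eq:gap}
\frac{g}{32\lambda}>2^{(c\log N)^{1-\epsilon}} .
\end{equation}
It suffices to prove our theorems for $\epsilon\in(0,1)$. We may also assume throughout that $N$ is large, since smaller systems can be solved by exhaustive search.

\begin{proof}[Proof of Theorem~\ref{thm:mc}]
Apply Theorem~\ref{thm:amc} with $\beta=1-\epsilon/2$, and output the conflict graph together with $k=\lambda L$. In the YES case, the graph is $k$-colorable.

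In the NO case, any assignment of $k$ colors has a class $X$ with at least $M/\lambda$ views. If $X$ meets more than $M/g$ tests, then $|\val_X(z)|>g$ for some $z$. Otherwise, $X$ has at least $g/\lambda$ views of one test. Either way, $X$ contains a clique of size at least $g/\lambda$. The graph has $N^{O(1)}$ vertices, so~\eqref{eq:gap} finishes the proof.
\end{proof}

\subsection{Lines in Small Subsets of $\F^3$}

The next lemma says that if a subset of $\F^3$ is not much larger than a plane, then a few planes account for all but a few of the lines inside it. Its second part is the hairbrush argument of~\cite{Wol99}.

\begin{lemma}
\label{lem:lines}
Let $b$ be a positive integer, let $\F$ be a field of size $q\geq32b$, and let $A\subseteq\F^3$ with $|A|\leq bq^2$. Call a plane \emph{rich} if it contains at least $q^2/4$ points of $A$. Then:
\begin{enumerate}
\item There are at most $8b$ rich planes.
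\item At most $3b^2q$ lines are contained in $A$ but in no rich plane.
\end{enumerate}
\end{lemma}
\begin{proof}
Two distinct planes share at most $q$ points. Hence, $8b$ rich planes would cover at least
\[
8b\cdot\frac{q^2}{4}-\binom{8b}{2}q>2bq^2-32b^2q\geq bq^2
\]
points of $A$, which is impossible. This proves the first part.

Let $\mathcal L$ be the set of lines in the second part, and fix $\ell_0\in\mathcal L$. Every other line of $\mathcal L$ that intersects $\ell_0$ lies in exactly one plane $\Pi$ containing $\ell_0$. Let $s_\Pi$ be the number of these lines in $\Pi$. Any $s$ of them cover at least
\[
s(q-1)-\binom s2=\frac{s(2q-1-s)}2
\]
points of $A\cap(\Pi\setminus\ell_0)$. For $s=q$, this is at least $q^2/4$. As $\Pi$ contains $\ell_0$, it is not rich, and so $s_\Pi\leq q-1$. Taking $s=s_\Pi$ now gives $|A\cap(\Pi\setminus\ell_0)|\geq s_\Pi q/2$. The sets $\Pi\setminus\ell_0$ are pairwise disjoint. Therefore $\ell_0$ intersects at most $\sum_\Pi s_\Pi\leq 2|A|/q\leq2bq$ other lines of $\mathcal L$.

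For $a\in A$, let $\delta(a)$ be the number of lines of $\mathcal L$ through $a$. Then $\sum_a\delta(a)=q|\mathcal L|$, and the bound above gives $\sum_a\delta(a)^2\leq(q+2bq)|\mathcal L|\leq3bq|\mathcal L|$. By the Cauchy--Schwarz inequality,
\[
q^2|\mathcal L|^2\leq|A|\sum_a\delta(a)^2\leq bq^2\cdot3bq|\mathcal L|,
\]
so $|\mathcal L|\leq3b^2q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:amc}}
\label{subsec:amc-proof}

\noindent\textbf{Reduction.} Let $P_e=0$, $e\in[N]$, be the equations from Theorem~\ref{thm:qs}. By adding dummy variables and deleting unused ones, we may assume that $P_e$ is a polynomial in a set $V_e$ of exactly $d\geq1$ variables, and that every variable is in some $V_e$. We call these the original variables. For each $e$, we add two new variables $h_{e,1},h_{e,2}$ and put $W_e=V_e\cup\{h_{e,1},h_{e,2}\}$. Set
\[
\kappa=d+2,\qquad g=\lfloor q^{1/(2\kappa+2)}\rfloor,\qquad b=4\kappa g^2 .
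\]
Then $g=2^{\Omega((\log N)^\beta)}$. For large $N$ we have $g\geq16(32\kappa)^\kappa$, and hence
\begin{equation}
\label{eq:q}
q\geq g^{2\kappa+2}\geq16g(8b)^\kappa .
\end{equation}
The view system is the following.
\begin{enumerate}
\item The alphabet is $\F$. There is a position $(v,x)$ for each variable $v$, original or new, and each point $x=(x_1,x_2)\in\F^2$. Its weight is the number of $e$ with $v\in W_e$. Thus $K=\kappa Nq^2$.
\item There is a test $(e,\ell)$ for each $e\in[N]$ and each line $\ell\subseteq\F^2$ that does not contain the origin. Thus $M=N(q^2-1)$. The scope of this test is $W_e\times\ell$.
\item A view of $(e,\ell)$ is a tuple of affine functions $f_v:\ell\to\F$, $v\in W_e$, such that
\begin{equation}
\label{eq:test}
P_e\big((f_v(x))_{v\in V_e}\big)=x_1f_{h_{e,1}}(x)+x_2f_{h_{e,2}}(x)\qquad\text{for all }x\in\ell .
\end{equation}
It gives the value $f_v(x)$ to the position $(v,x)$.
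\end{enumerate}

We check that all tests have the same number of views. Since $\ell$ misses the origin, no nontrivial linear combination of $x_1,x_2$ vanishes on $\ell$. So the restrictions of $x_1,x_2$ form a basis of the two-dimensional space of affine functions on $\ell$. Consequently, the linear map
\[
(f_1,f_2)\mapsto x_1f_1+x_2f_2
\]
sends the four-dimensional space of pairs of affine functions on $\ell$ onto the space of polynomials of degree at most $2$ on $\ell$. The latter has dimension $3$, as $q\geq3$. The kernel is therefore one-dimensional, and it is spanned by $(x_2,-x_1)$. It follows that each of the $q^{2d}$ choices of $(f_v)_{v\in V_e}$ extends to exactly $q$ views, which differ by multiples of $(x_2,-x_1)$ in the two new variables. Hence $L=q^{2d+1}$. Since $d$ is a constant and $q\leq N^{O(1)}$, the reduction runs in polynomial time.

\smallskip\noindent\textbf{Completeness.} Let $(a_v)$ be a solution of all the equations. We choose random affine functions $\varphi_v:\F^2\to\F$. For each original variable $v$, let
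\[
\varphi_v(x)=a_v+\rho_{v,1}x_1+\rho_{v,2}x_2,
\]
where all the $\rho_{v,i}\in\F$ are independent and uniform. The polynomial $P_e((\varphi_v(x))_{v\in V_e})$ has degree at most $2$ and constant term $0$. So it can be written as $x_1H_{e,1}(x)+x_2H_{e,2}(x)$ with $H_{e,1},H_{e,2}$ affine. Fix such an expression, choose a fresh uniform $\gamma_e\in\F$, and let
\[
\varphi_{h_{e,1}}=H_{e,1}+\gamma_ex_2,\qquad \varphi_{h_{e,2}}=H_{e,2}-\gamma_ex_1 .
\]
For every test $(e,\ell)$, the restrictions to $\ell$ of the $\varphi_v$, $v\in W_e$, satisfy~\eqref{eq:test} and so form a view. These $M$ views are an independent set of the conflict graph, because all of them agree with the assignment $(v,x)\mapsto\varphi_v(x)$.

The view obtained for a fixed test $(e,\ell)$ is uniform among its $L$ views. Indeed, as $x_1,x_2$ form a basis, the restrictions of the $\varphi_v$, $v\in V_e$, are independent uniform affine functions on $\ell$. Once all the $\rho_{v,i}$ are fixed, the $q$ values of $\gamma_e$ give the $q$ possible extensions.

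Now sample $\lambda L$ such independent sets, independently of each other. The expected number of views that lie in none of them is
\[
ML(1-1/L)^{\lambda L}\leq ML\exp(-\lambda)<1 .
\]
So some $\lambda L$ independent sets cover all the views, and $\chi(G)\leq\lambda L$.

\smallskip\noindent\textbf{Soundness.} Suppose that no assignment satisfies more than $2N/q$ equations. Let $X$ be a set of views with $\avg(X)\leq g$. We show that $X$ meets at most $M/g$ tests.

For each variable $v$, let
\[
A_v=\{(x,y)\in\F^2\times\F: y\in\val_X(v,x)\}.
\]
By the choice of weights, $\sum_{e}\sum_{v\in W_e}|A_v|=K\cdot\avg(X)\leq g\kappa Nq^2$. Call an equation $e$ \emph{light} if $|A_v|\leq bq^2$ for all $v\in W_e$. At most $g\kappa N/b=N/(4g)$ equations are not light.

Consider a variable $v$ with $|A_v|\leq bq^2$. By~\eqref{eq:q}, Lemma~\ref{lem:lines} applies to $A_v$. Let $\Phi_v$ be the set of affine functions $\F^2\to\F$ whose graph is a rich plane for $A_v$, so that $|\Phi_v|\leq8b$. For all other variables, put $\Phi_v=\emptyset$.

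For $v$ with $|A_v|\leq bq^2$, call a line $\ell\subseteq\F^2$ \emph{bad for $v$} if some affine function $f:\ell\to\F$ has its graph inside $A_v$ but is not the restriction of a member of $\Phi_v$. The graph of such an $f$ is a line of $\F^3$ that projects onto $\ell$. A plane that contains it is either $\ell\times\F$ or the graph of an affine extension of $f$. So either the graph of $f$ lies in no rich plane, or $\ell\times\F$ is rich. By Lemma~\ref{lem:lines}, at most $3b^2q+8b\leq4b^2q$ lines are bad for $v$.

Call a light equation $e$ \emph{solved} if there are $\varphi_v\in\Phi_v$, $v\in V_e$, with $P_e((\varphi_v(0))_{v\in V_e})=0$. To count these equations, choose $\varphi_v\in\Phi_v$ uniformly and independently for each original variable $v$, and give $v$ the value $\varphi_v(0)$. If $\Phi_v$ is empty, give $v$ the value $0$. Each solved equation is satisfied with probability at least $(8b)^{-d}$. By~\eqref{eq:q}, the number of solved equations is therefore at most
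\[
(8b)^d\cdot\frac{2N}q\leq\frac N{4g}.
\]

Finally, let $e$ be light and not solved. For each tuple $\varphi\in\prod_{v\in W_e}\Phi_v$, the polynomial
\[
Q_\varphi(x)=P_e\big((\varphi_v(x))_{v\in V_e}\big)-x_1\varphi_{h_{e,1}}(x)-x_2\varphi_{h_{e,2}}(x)
\]
has degree at most $2$, and $Q_\varphi(0)\neq0$. If $Q_\varphi$ vanishes on all $q\geq3$ points of a line, then it is divisible by the equation of that line. So it vanishes on at most two lines.

Suppose that $X$ contains a view $(f_v)_{v\in W_e}$ of $(e,\ell)$, and that $\ell$ is not bad for any $v\in W_e$. The graph of each $f_v$ lies in $A_v$, so $f_v$ is the restriction of some $\varphi_v\in\Phi_v$. By~\eqref{eq:test}, the corresponding $Q_\varphi$ vanishes on $\ell$. Hence, the number of lines $\ell$ for which $X$ meets $(e,\ell)$ is at most
\[
4\kappa b^2q+2(8b)^\kappa\leq2(8b)^\kappa q\leq\frac{q^2}{8g}\leq\frac{q^2-1}{4g}.
\]
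Here, the first inequality uses $4\kappa\leq b$ and $\kappa\geq3$, and the second uses~\eqref{eq:q}.

We have split the equations into three groups: those that are not light, those that are solved, and the rest. Each group contributes at most $M/(4g)$ tests met by $X$. So $X$ meets fewer than $M/g$ tests. \qed

\section{Permutation Flow Shop}
\label{sec:pfs}

\subsection{From Average Monochromatic Clique to Permutation Flow Shop}

One reduction serves both objectives, because in the NO case even the first half of any schedule is slow.

\begin{lemma}
\label{lem:pfs}
There is a polynomial time reduction that takes an instance of \amc$(g)$ and outputs a positive integer $U$ and a permutation flow shop with $m$ machines, an even number $n$ of jobs, and processing times in $\{0,1\}$, such that:
\begin{enumerate}
\item (Completeness.) In the YES case, some schedule $\pi$ has $C_\pi(m,n)\leq4\lambda LU$.
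\item (Soundness.) In the NO case, every schedule $\pi$ has $C_\pi(m,n/2)\geq gLU/4$.
\end{enumerate}
\end{lemma}

We prove the lemma in Section~\ref{subsec:pfs-proof}, after deriving the main theorems from it.

\begin{proof}[Proof of Theorems~\ref{thm:makespan} and~\ref{thm:sum}]
Compose Theorem~\ref{thm:amc}, for $\beta=1-\epsilon/2$, with Lemma~\ref{lem:pfs}. The resulting flow shop has $nm\leq N^c$ for a constant $c$ that depends only on $\epsilon$. Note that $C_\pi(m,t)$ is non-decreasing in $t$.

In the YES case, some schedule has makespan at most $4\lambda LU$, and hence total completion time at most $4n\lambda LU$. In the NO case, each of the last $n/2$ jobs of any schedule finishes at time at least $gLU/4$. So the makespan is at least $gLU/4$, and the total completion time is at least $ngLU/8$. For both objectives, the two cases differ by a factor of at least $g/(32\lambda)$. By~\eqref{eq:gap}, this exceeds $2^{(\log nm)^{1-\epsilon}}$.
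\end{proof}

\begin{remark}
Operations of length zero are not essential. Replacing each $p_{i,j}$ by $(n+m)p_{i,j}+1$ changes $C_\pi(m,t)$ to $(n+m)C_\pi(m,t)+m+t-1$. This costs at most a factor of $2$ in the gap, so both theorems also hold for strictly positive processing times.
\end{remark}

\begin{remark}
\label{rem:poly}
For constant $d$, the composed reduction runs in time polynomial in $N$ and $q$, and its gap is $q^{\Omega(1)}/O(\log Nq)$. Suppose that Theorem~\ref{thm:qs} holds for $\beta=1$, which is an algebraic form of the Sliding Scale Conjecture~\cite{BGLR93}. Then the same proof shows that both objectives are NP-hard to approximate within $(nm)^\delta$ for some constant $\delta>0$.
\end{remark}

\subsection{Proof of Lemma~\ref{lem:pfs}}
\label{subsec:pfs-proof}

\noindent\textbf{Reduction.} Fix an ordering of the set $Z\times\Sigma$, and let
\[
D=|Z\times\Sigma|,\qquad w=2DM,\qquad U=wK,\qquad T=LD .
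\]
For each view $(r,f)$ and each $u\in[U]$, there is a job $(u,r,f)$, which we call a copy of that view. Thus $n=UML$. The machines are listed below from first to last. Every processing time that is not specified is $0$.
\begin{enumerate}
\item \emph{Balancing machines.} There are $T$ consecutive \emph{passes} of $M$ machines each. On the $r$-th machine of a pass, every copy of every view of the test $r$ has processing time $1$.
\item \emph{Counting machines.} There are $L+1$ consecutive \emph{sweeps}. Each sweep consists of $D$ \emph{blocks}, one for each $(z,y)\in Z\times\Sigma$, in the fixed order. A block for $(z,y)$ consists of one \emph{group} of $w\mu(z)$ machines for each $(u,r)\in[U]\times[M]$. The groups appear in \emph{decreasing} lexicographic order of $(u,r)$. On each machine of the group $(u,r)$, the jobs with processing time $1$ are the jobs $(u,r,f)$ with $z\in Z_r$ and $f(z)=y$.
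\end{enumerate}
There are $m=TM+(L+1)|\Sigma|MU^2$ machines. The weights are given in unary, so the reduction takes polynomial time.

\smallskip\noindent\textbf{Completeness.} Let $R=\lambda L$, and partition the views into independent sets $X_1,\ldots,X_R$, some of which may be empty. The schedule has $R$ consecutive \emph{phases}. Phase $c$ consists of all copies $(u,r,f)$ of the views in $X_c$, in \emph{increasing} lexicographic order of $(u,r)$. This order is well defined, since $X_c$ has at most one view of each test. We fix a chain and bound its length on the two kinds of machines separately.

For the balancing machines, divide each phase into $U$ \emph{rounds} according to the value of $u$. A round contains at most one job from each test, so each balancing machine has at most one cell in each round. Along the chain, the machine and the round are both non-decreasing. There are $TM$ balancing machines and $RU$ rounds. So the number of cells of the chain on these machines is at most
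\[
TM+RU\leq(L+R)U .
\]

For the counting machines, first fix a phase $c$ and a single block, say for $(z,y)$. Consider two cells in this phase and block, with jobs $(u,r,f)$ and $(u',r',f')$ such that $(u,r)<(u',r')$. The first cell has a strictly earlier job and a strictly later machine than the second, so they cannot both be on the chain. Hence, all cells of the chain in this phase and block have the same pair $(u,r)$. They thus belong to one job and one group, and there are at most $w\mu(z)$ of them. There are none unless $y\in\val_{X_c}(z)$.

Since $X_c$ is independent, the number of cells of the chain in phase $c$ and a single sweep is therefore at most
\[
\sum_{z\in Z}w\mu(z)\,|\val_{X_c}(z)|\leq wK=U .
\]
The sweep and the phase are both non-decreasing along the chain, so the chain visits at most $L+R$ such pairs. It thus has at most $(L+R)U$ cells on the counting machines. By Proposition~\ref{prop:chain}, the makespan is at most $2(L+R)U\leq4\lambda LU$.

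\smallskip\noindent\textbf{Soundness.} Let $\pi$ be any schedule. Split its first $n/2$ jobs into $T$ consecutive intervals $I_1,\ldots,I_T$, each with $n/(2T)=M^2K$ jobs. Call $I_t$ \emph{concentrated} if some test $r_t$ accounts for at least $g|I_t|/M$ of its jobs, and \emph{spread} otherwise. We find a long chain in each of two cases.

Suppose first that at least $T/2$ intervals are concentrated. For each concentrated interval $I_t$, take all the cells of its jobs on the $r_t$-th machine of the $t$-th pass. As $t$ grows, both the machines and the jobs move forward, so these cells form a chain. Its length is at least
\[
\frac T2\cdot\frac gM\cdot\frac n{2T}=\frac{gLU}4 .
\]

Now suppose that more than $T/2$ intervals are spread. Let $Y_t$ be the set of views that have a copy in $I_t$. If $I_t$ is spread, then $Y_t$ meets more than $M/g$ tests. We are in the NO case, so $\avg(Y_t)>g$.

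Number the blocks of all the sweeps consecutively from $1$ to $(L+1)D=T+D$. Choose $s\in[D]$ uniformly at random, and match each interval $I_t$ with block number $t+s$. Say that this is a block for $(z,y)$. If $y\in\val_{Y_t}(z)$, then some job $(u,r,f)\in I_t$ has $z\in Z_r$ and $f(z)=y$. In that case, we take the $w\mu(z)$ cells of one such job in this block. Both the blocks and the intervals move forward with $t$, so the cells taken form a chain for every $s$.

For fixed $t$, the blocks $t+1,\ldots,t+D$ include exactly one block for each element of $Z\times\Sigma$. So the expected number of cells taken from $I_t$ is
\[
\frac1D\sum_{z\in Z}w\mu(z)\,|\val_{Y_t}(z)|=\frac UD\cdot\avg(Y_t).
\]
Summing over the spread intervals, some choice of $s$ gives a chain of length at least
\[
\frac T2\cdot\frac UD\cdot g=\frac{gLU}2 .
\]

In both cases, the chain uses only the first $n/2$ jobs. Proposition~\ref{prop:chain} gives $C_\pi(m,n/2)\geq gLU/4$. \qed

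\section{Conclusion}
\label{sec:conclusion}

Three questions are left open by this work.
\begin{enumerate}
\item Our hardness factor is smaller than every fixed power of $nm$, so it does not match the $O(\sqrt{\min\{n,m\}})$ algorithm. Remark~\ref{rem:poly} gives a polynomial factor only under a conjecture. Is there a polynomial hardness factor under $\mathsf P\neq\mathsf{NP}$? In the other direction, can an algorithm beat the exponent $\frac12$?
\item There is a PTAS for every fixed number of machines, whereas our instances have more machines than jobs. How fast must $m$ grow with $n$ before constant factors become impossible?
\item Our soundness proof needs a single order for all machines, and it gives nothing when jobs may overtake each other. Does the flow shop with overtaking, in which every job still visits every machine, have a constant factor approximation algorithm?
\end{enumerate}

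\end{document}
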